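\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand\Z{\mathbb Z}
\newcommand\Q{\mathbb Q}
\newcommand\R{\mathbb R}
\newcommand\E{\mathbb E}
\newcommand\PP{\mathbb P}
\newcommand\LL{\mathcal L}
\newcommand\uu{\mathbf u}
\newcommand\Sing{\mathfrak S}
\newcommand\eps{\varepsilon}
\newcommand\lap{\lessapprox}
\newcommand\den{\operatorname{den}}
\newcommand\leg[2]{\bigl(\tfrac{#1}{#2}\bigr)}

\begin{document}
\title[Chowla's conjecture at the square-root barrier]{Chowla's conjecture for ternary polynomials at the square-root barrier}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Liouville function has mean zero on the values of $x^2+y^3+z^6$ and of $x^2+y^4+z^4$, when each power ranges up to $N$. There are only about $N$ such triples, so square-root cancellation in the circle method gives nothing beyond the trivial bound. More generally, we obtain an asymptotic formula for the sum of any bounded multiplicative function over these polynomials, and over any sum of a quadratic, a cubic and a sextic in separate variables. In particular, the largest prime factor of their values obeys Dickman's law.
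\end{abstract}
\maketitle

\section{Introduction}

This paper concerns the sums
\begin{equation}\label{sum}
\sum_{x\le N^{1/k_0}}\ \sum_{y\le N^{1/k_1}}\ \sum_{z\le N^{1/k_2}}\lambda(x^{k_0}+y^{k_1}+z^{k_2}),
\end{equation}
where $\lambda$ is the Liouville function and $k_0,k_1,k_2\ge2$ are fixed. The number of terms is about $N^\sigma$, where $\sigma=1/k_0+1/k_1+1/k_2$. Chowla's conjecture \cite{Ch}, extended to polynomials in several variables, predicts that \eqref{sum} is $o(N^\sigma)$.

Results of this type in several variables come mainly from two sources. One is a factorization of the polynomial over a number field, as in the work of Friedlander--Iwaniec \cite{FI}, Helfgott \cite{He} and Frantzikinakis--Host \cite{FH}. The other is the circle method; see Destagnol--Sofos \cite{DS} and Wang--Yang \cite{WY}, the latter of whom treat sums of four cubes and of eight fourth powers. There $\lambda$ is removed from the minor arcs by Cauchy--Schwarz and Parseval. At best this bounds \eqref{sum} by $N^{(1+\sigma)/2}$, so it requires $\sigma>1$.

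Recently Grimmelt, Merikoski, Pandey and Pascadi \cite{GMPP} obtained cancellation in $\sum_{x\le\sqrt N}\mu(x^2+s)$ for almost all $s\le N^{1/2-o(1)}$. They average over an interval of $s$, which gives no information on a thin set such as $\{y^3+z^6\le N\}$.

The boundary $\sigma=1$ consists of the triples $(2,3,6)$, $(2,4,4)$ and $(3,3,3)$. To our knowledge none of them has been treated. We settle the first two. Fix a polynomial
\[
F(x,y,z)=ax^2+bx+g(y)+h(z)
\]
with integer coefficients and $a>0$. Put $k_1=\deg g$ and $k_2=\deg h$, and assume that either
\begin{itemize}
\item[(I)] $k_1=3$ and $k_2=6$; or
\item[(II)] $k_1=k_2=4$ and $g(y)=g_0y^4$.
\end{itemize}
Arithmetic functions are extended evenly to $\Z$, with value $0$ at $0$.

\begin{theorem}[Main theorem]\label{main}
As $N\to\infty$,
\[
\sum_{y\le N^{1/k_1}}\ \sum_{z\le N^{1/k_2}}\Big|\sum_{x\le\sqrt N}\lambda(F(x,y,z))\Big|=o(N).
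\]
The same holds with the M\"obius function in place of $\lambda$.
\end{theorem}

This is a special case of a comparison theorem. Call $f:\Z\to\mathbb C$ \emph{decomposable} if $|f|\le1$ and there are $1$-bounded functions $\alpha,f^*$ such that
\[
f(p_1p_2n)=\alpha(p_1)\alpha(p_2)f^*(n)
\]
whenever $p_1,p_2$ are distinct primes not dividing $2an$. Every $1$-bounded multiplicative function is decomposable, as is every $1$-bounded function of $\Omega(n)$. Let $\rho_W(t)$ be the number of $x$ modulo $W$ with $ax^2+bx\equiv t\pmod W$.

\begin{theorem}\label{general}
For every $\delta>0$ there is a positive integer $W$ such that, for all sufficiently large $N$ and all decomposable $f$,
\[
\sum_{y\le N^{1/k_1}}\ \sum_{z\le N^{1/k_2}}\Big|\sum_{x\le\sqrt N}f(F(x,y,z))-\sum_{1\le t\le aN}f(t+g(y)+h(z))\frac{\rho_W(t)}{2\sqrt{at}}\Big|\le\delta N.
\]
\end{theorem}

The function $f$ may depend on $N$. Since $\rho_W$ has mean one, partial summation evaluates the sum over $t$ whenever $f$ has the same mean value on all progressions of fixed modulus. Thus Theorem \ref{main} follows from the prime number theorem in progressions. The corresponding facts for smooth numbers, and for $\phi(T^{\Omega(n)}w)$ \cite[Corollary 1.16]{BR}, give the following.

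\begin{corollary}
Let $(x,y,z)$ be uniformly distributed in the box of Theorem \ref{main}, and let $N\to\infty$.
\begin{itemize}
\item[(i)] For fixed $u\ge1$, the probability that $F(x,y,z)$ has no prime factor exceeding $N^{1/u}$ tends to Dickman's function $\rho(u)$.
\item[(ii)] Let $T$ be a uniquely ergodic continuous map of a compact metric space, with invariant measure $\nu$. For every point $w$ and continuous $\phi$, the mean of $\phi(T^{\Omega(F(x,y,z))}w)$ tends to $\int\phi\,d\nu$.
\end{itemize}
\end{corollary}

Our savings are small powers of $\log N$ at best, and are too weak to detect prime values of $F$. The quadratic variable is essential, so we obtain nothing for sums of three cubes.

\subsection{Overview of proof}

Take $F=x^2+s$ with $s=y^3+z^6$, and let $r(n)$ count the representations of $n$. As in K\'atai's criterion \cite{Ka}, we study $\sum_nr(pn)r(qn)$ for distinct primes $p,q$. These will be of size a small power of $\log N$. For given $s,s'$ we must count solutions of
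\[
qx^2-px'^2=m,\qquad m=ps'-qs.
\]
We expand this count in Hecke characters of $\Q(\sqrt{pq})$. The non-trivial characters are estimated in absolute value by a sieve, in the manner of Holowinsky \cite{Hol}. The trivial character produces a sum of $\leg{pq}d$ over the divisors $d\le\sqrt{|m|}$ of $m$.

Divisors up to a point slightly below $\sqrt N$ correspond to very wide major arcs. We do not evaluate their contribution. Instead we use the method of Matom\"aki and Radziwi{\l}{\l} \cite{MR}, in its form for Dirichlet characters \cite[\S5]{MRT}, to show that the large denominators do not correlate with $f$.

For divisors near $\sqrt N$ we use ideas of Hooley \cite{Ho1,Ho2}, whose $\Delta$-function has been applied to sums of powers in \cite{Ho2,BT2} and at the square-root barrier in \cite{BMW}. If $m$ has unusually many prime factors, then the sum of $\leg{pq}d$ over these divisors is small on average, a phenomenon studied by de la Bret\`eche and Tenenbaum \cite{BT1}. Otherwise $d$ or $m/d$ has unusually few prime factors, and so lies in a sparse set.

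We then need a large value estimate, saying that the exponential sum over $s$ does not concentrate on fractions with such denominators. In case (I) this follows from the large sieve, because $z$ is short. In case (II) neither variable is short, and we exploit the average over $p$. Concentration would persist under repeated multiplication by small primes, and this contradicts a bound for rational points on quartic surfaces.

\section{Notation and preliminaries}

We write $e(t)=\exp(2\pi it)$, and $n\sim U$ means $U<n\le2U$. The letters $p,q,\ell$ denote primes unless stated otherwise. The denominator of $\xi\in\Q/\Z$ is $\den\xi$. We write $\tau$ for the divisor function, $*$ for Dirichlet convolution, and $\omega(n;I)$ for the number of primes in $I$ dividing $n$. Put
\[
X=N^{1/2},\quad Y=2N^{1/k_1},\quad Z=N^{1/k_2},\quad \LL=\log N,\quad L=\log\log N,\quad\kappa=10^{-5}.
\]
Fix a sufficiently small $\eps>0$. Let $P_i,Q_i$ be the following quantities, rounded to powers of two:
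\[
P_0=\LL^{1/\eps},\quad Q_0=\LL^{1/\eps^2};\qquad P_1=\LL^{\eps^2},\quad Q_1=\LL^{\eps};\qquad P_2=\exp(L^2),\quad Q_2=\exp(L^3).
\]
Set $D=X/Q_1^{10}$. Implied constants may depend on fixed data, including $\eps$. So may the constant $c>0$, which can change from line to line. We write $A\lap B$ for $A\ll B\LL^{o(1)}$. A quantity is \emph{negligible} if it is $O_A(\LL^{-A})$ for every $A$.

Let $(y,z)$ and $(y',z')$ be independent uniform integer points of $[1,Y]\times[1,Z]$, and put $s=g(y)+h(z)$ and $s'=g(y')+h(z')$. We use $\PP$ and $\E$ for probability and expectation. In this section $g,h$ may be any integer polynomials of degrees $(3,6)$ or $(4,4)$.

\subsection{Congruences and the large sieve}

We use the following classical facts, for $g$ and likewise for $h$. If $(j,d)=1$, the mean of $e(jg(y)/d)$ over $y$ modulo $d$ is $O(d^{-1/k_1+o(1)})$. It is $O(d^{-1/2})$ if $d$ is a prime or the square of a prime. Uniformly in $t$, the proportion of $y$ with $g(y)\equiv t\pmod{\ell^\nu}$ is $O(\min(\ell^{-1},\ell^{-\nu/6}))$.

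Every $d>N^{1/100}$ has a prime factor above $N^{1/100}$ or a divisor in $(N^{1/100},N^{1/50}]$. Hence
\begin{equation}\label{largemod}
\#\{y\le Y':g(y)\equiv t\ (d)\}\ll Y'N^{-1/700}\qquad(d>N^{1/100},\ Y'\ge N^{1/7}).
\end{equation}
For a fixed polynomial $g$ of degree at least $3$, one has
\begin{equation}\label{paucity}
\#\{y_1,\dots,y_4\le U:g(y_1)+g(y_2)=g(y_3)+g(y_4)\}\ll U^2;
\end{equation}
see \cite[Theorem 1.2]{Br}. By Cauchy--Schwarz it follows that, for any positive integers $p,q$,
\begin{equation}\label{diag}
\PP(ps'=qs)\ll1/X.
\end{equation}

We use the large sieve \cite[Chapter 7]{IK} in the form
\[
\sum_{\den\xi\le Q}\Big|\sum_{|n|\le U}\beta(n)e(n\xi)\Big|^2\ll(Q^2+U)\sum_n|\beta(n)|^2,
\]
together with its dual and its version for primitive characters.

\begin{lemma}\label{few}
Let $\Pi,Q\ge2$, $0<\vartheta<1$, $|\alpha(p)|\le1$ and $\nu=\lceil2\log Q/\log\Pi\rceil$. There are $O((2\nu/\vartheta^2)^\nu)$ primitive characters $\psi$ of conductor at most $Q$ with $|\sum_{p\sim\Pi}\alpha(p)\psi(p)|\ge\vartheta\Pi$. In particular, if $\exp(L^2/2)\le\Pi\le N$, $Q=N^3$ and $\vartheta=\frac12\Pi^{-\kappa}$, there are at most $N^{14\kappa+o(1)}$.
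\end{lemma}

\begin{proof}
By the large sieve, the $2\nu$-th moment of these sums is $O((2\Pi)^\nu\nu!\,\Pi^\nu)$. In the special case, $\Pi^\nu\le N^7$ and $(8\nu)^\nu=N^{o(1)}$.
\end{proof}

\subsection{Divisor bounds}

Throughout this subsection $m=ps'-qs$, where either $p=q=1$ or $p,q\le Q_1$ are distinct primes.

A \emph{block} is an interval $(\exp(2^i),\exp(2^{i+1})]$. Let $R_0$ and $R_1$ be $\exp(L^2)$ and $N^{1/L^2}$, rounded down to endpoints of blocks. For $m\ne0$, let $m^\flat$ be the product of the primes in $(R_0,R_1]$ which divide $m$ exactly once. Let $\uu$ be a random squarefree number containing each $\ell\in(R_0,R_1]$ independently with probability $1/\ell$. A \emph{cell} is a product of four progressions inside the range of $(y,z,y',z')$, each with at least $N^{1/7}$ terms and common difference at most $R_0$.

The next lemma is a uniform, slightly lossy bound of Nair--Tenenbaum type \cite{NT}. As in \cite[\S6]{MRT}, we discard integers with atypical factorization, so that divisor functions are majorized in terms of a small divisor at a cost of $\LL^{o(1)}$.

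\begin{lemma}\label{sieve}
There is a function $\Lambda=\LL^{o(1)}$ with the following properties. Call $m$ \emph{typical} if
\[
|m|\ge N\exp(-L^2),\qquad\omega(m^\flat)\le L^{3/2},\qquad\tau(m/m^\flat)\le\Lambda.
\]
\begin{itemize}
\item[(i)] For each $A$ we have $\E1_{m\ne0}\tau(m)^A\ll_A\LL^{O_A(1)}$. The probability that $m$ is not typical is negligible.
\item[(ii)] If $\mathcal E$ is a disjoint union of cells and $\Phi\ge0$, then
\[
\E1_{\mathcal E}1_{m\ \mathrm{typical}}\Phi(m^\flat)\ll\PP(\mathcal E)\,\E\Phi(\uu).
\]
\end{itemize}
\end{lemma}

\begin{proof}
Let $\varrho(d)$ be the proportion of $(y,z,y',z')$ modulo $d$ with $d\mid m$. It is multiplicative, and $\varrho(\ell^\nu)\ll\min(\ell^{-1},\ell^{-\nu/6})$. For $\ell>R_0$, the bounds for complete sums give $\varrho(\ell)=\ell^{-1}+O(\ell^{-2})$ and $\varrho(\ell^2)\ll\ell^{-2}$.

Any $n\le N^2$ is a product of $O(1)$ factors, each prime or at most $N^{1/20}$. So $\tau(n)\le(2\tau(d))^{O(1)}$ for some $d\mid n$ with $d\le N^{1/20}$. Since $\PP(d\mid m)\ll\varrho(d)$ for $d\le N^{1/6}$, the first claim follows.

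Now take $n=|m|/m^\flat$. We may enlarge $d$ to a divisor of $n$ below $N^{1/10}$ in which no prime of $(R_0,R_1]$ occurs exactly once. Therefore
\[
\E1_{m\ne0}\tau(m/m^\flat)^A\ll_A\prod_{\ell\le N,\ \ell\notin(R_0,R_1]}\Big(1+\frac{O_A(1)}\ell\Big)\ll_AL^{O_A(1)}.
\]
Markov's inequality, with $A\to\infty$ slowly, provides $\Lambda$. With $J=\lceil L^{3/2}\rceil$ we have $R_1^J=N^{o(1)}$, so $\PP(\omega(m^\flat)\ge J)\ll L^J/J!$ is negligible. Finally, fixing all variables except $y$ gives
\begin{equation}\label{small}
\PP(|m|\le N/R)\ll R^{-1/6}\qquad(1\le R\le N).
\end{equation}
This proves (i).

For (ii), fix a cell and a value $u$ of $m^\flat$ for typical $m$, so that $u=N^{o(1)}$. Let $d$ be squarefree, coprime to $u$, and composed of primes in $(R_0,R_1]$. The conditional probability that every $\ell\mid ud$ divides $m$ exactly once is
\[
\prod_{\ell\mid ud}(\varrho(\ell)-\varrho(\ell^2))+O((ud)^2N^{-1/7}).
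\]
An upper bound sieve of level $N^{1/100}$ now bounds the conditional probability of $m^\flat=u$ by $O(\PP(\uu=u))$.
\end{proof}

By (i) and Cauchy--Schwarz, events of negligible probability may be discarded from the expectation of any quantity bounded by $1_{m\ne0}(\LL\tau(m))^{O(1)}$. We do so without further comment.

Let $\Delta(n)=\max_t\#\{d\mid n:t<\log d\le t+1\}$, so that $\Delta(nn')\le\tau(n)\Delta(n')$. We bound $\Delta$ by the moment recursion of Maier and Tenenbaum; see \cite{HT,KT}.

\begin{lemma}\label{delta}
Let $R\in[R_0,R_1]$ be an endpoint of a block, and let $\uu'$ be the part of $\uu$ composed of primes above $R$. Let $\mathcal F$ be an event determined by the numbers of primes of $\uu'$ in the blocks. Then
\[
\E1_{\mathcal F}\Delta(\uu')\lap\PP(\mathcal F)+1/\log R.
\]
Consequently, for a disjoint union of cells $\mathcal E$,
\begin{equation}\label{deltam}
\E1_{\mathcal E}1_{m\ \mathrm{typical}}\Delta(m)\lap\PP(\mathcal E).
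\end{equation}
\end{lemma}

\begin{proof}
The event $\omega(\uu')>10L$ contributes at most $2^{-10L}\E4^{\omega(\uu')}\ll\LL^{-1}$. Condition on the block counts, with total $n\le10L$. At the cost of a bounded factor, we may draw the $n$ primes independently from their blocks, with weights $1/(\ell-1)$.

Let $\xi_1,\dots,\xi_n$ be their logarithms, ordered by block, with $\xi_i\in(T_i,2T_i]$. Then $\xi_i$ lies in any given unit interval with probability $O(1/T_i)$. Let $\Delta_i(t)$ count the subset sums of $\xi_1,\dots,\xi_i$ in $(t,t+1]$, and put $M_{i,k}=\int\Delta_i(t)^k\,dt$.

We have $\Delta_i(t)=\Delta_{i-1}(t)+\Delta_{i-1}(t-\xi_i)$. For $v\in[\xi,\xi+1]$ we also have $\Delta_{i-1}(t-\xi)\le\Delta_{i-1}(t-v)+\Delta_{i-1}(t-v+1)$. So the mean of $\Delta_{i-1}(t-\xi_i)^k$ over $\xi_i$ is $O_k(M_{i-1,k}/T_i)$. Now use
\[
(A+B)^k\le A^k+B^k+2^k(A^{k-1}B+AB^{k-1})
\]
and $M_{i,1}=2^i$. For $k\ge2$ we obtain
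\[
\E M_{i,k}\le2\,\E M_{i-1,k}+O_k(2^iT_i^{-1}\E M_{i-1,k-1}).
\]
By induction on $k$, it follows that $\E M_{n,k}\ll_k2^n(1+S)^{k-1}$, where $S=\sum_i2^i/T_i$. Since $\max_t\Delta_n(t)^k\le2^kM_{n,k}$, the conditional mean of $\Delta(\uu')$ is $O_k(2^{10L/k}(1+S))$. As $k$ is arbitrary, this is $\lap1+S$.

Now average over the block counts. Each of the $O(L)$ blocks $(\exp T,\exp2T]$ contributes
\[
\ll T^{-1}\prod_{R<\ell\le\exp 2T}(1+1/\ell)\ll1/\log R
\]
to $\E S$. This proves the first claim. The second follows from the case $R=R_0$ and Lemma \ref{sieve}(ii).
\end{proof}

Let $\eta=\eta(y,z)$ be $1$-bounded, and put $\eta'=\eta(y',z')$. Let $\phi\ge0$ satisfy $\phi(d)\le\phi(d')$ whenever $d\mid d'$. Then for $U\ge1$,
\begin{equation}\label{farey}
\sum_{\den\xi\le U}\frac{\phi(\den\xi)}{\den\xi}|\E\eta e(s\xi)|^2\ll\sum_{d\sim U}\frac{\phi(d)}d\sum_{j\bmod d}|\E\eta e(sj/d)|^2=\sum_{d\sim U}\phi(d)\,\E\eta\overline{\eta'}1_{d\mid s-s'}.
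\end{equation}
In particular, by \eqref{diag} and \eqref{deltam},
\begin{equation}\label{base}
\sum_{\den\xi\le X}\frac{(1+\omega(\den\xi))^6}{\den\xi}|\E\eta e(s\xi)|^2\lap1.
\end{equation}

\section{Applying the circle method}

We first complete the square. We replace $x$ by $2ax+b$, the polynomials $g,h$ by $4ag$ and $4ah-b^2$, and $f(n)$ by the decomposable function $1_{4a\mid n}f(n/4a)$. The polynomial becomes $x^2+g(y)+h(z)$, with $x\equiv b\pmod{2a}$. This congruence is understood in all sums over $x$.

Fix a smooth function $0\le V\le1$ with compact support in $(0,\infty)$. Let $\gamma(\xi)$ be the mean of $e(\xi x^2)$ over $x\equiv b\pmod{2a}$, so that $\gamma(\xi)\ll(\den\xi)^{-1/2}$. Put
\[
\theta(t)=\sum_{x^2=t}V(x/X),\qquad v(t)=\frac{V(\sqrt t/X)}{4a\sqrt t}1_{t>0},\qquad\theta_i(t)=v(t)\sum_{\xi\in\Xi_i}\gamma(\xi)e(-t\xi).
\]
Here $W=W_0!$ for a large fixed $W_0$, and
\[
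\Xi_0=\{\xi:\den\xi\mid4aW\},\quad\Xi_1=\{\xi:\den\xi\le N^{1/100}\},\quad\Xi_2=\{\xi:\den\xi\le D\}.
\]
The function $\theta_0$ is supported on the integers $t'=4at+b^2$, where it equals $V(\sqrt{t'}/X)\rho_W(t)/\sqrt{t'}$. So $\theta$ and $\theta_0$ give smoothed versions of the two inner sums in Theorem \ref{general}.

In case (I), let $\mathcal Y$ be the set of all positive integers up to $Y$. In case (II), let $\mathcal Y$ be the union, over powers of two $P\in[P_0,Q_0)$, of the sets
\begin{equation}\label{Ydef}
\{py_1:\ p\sim P,\ y_1\le N^{1/4}/P,\ y_1\text{ has no prime factor in }(P_0,2P]\}.
\end{equation}
Each element of $\mathcal Y\subset[1,Y]$ has exactly one such representation. An integer $y\le N^{1/4}$ outside $\mathcal Y$ either has no prime factor in $(P_0,Q_0]$, or has two, counted with multiplicity, in one of the intervals $(P,2P]$. By the sieve, these form a proportion $O(\eps)+o(1)$.

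Given $0\le\eta(y,z)\le1$ supported on $\mathcal Y\times[1,Z]$, define
\[
r(n)=\sum_{y,z}\eta(y,z)\,\theta(n-g(y)-h(z)),
\]
and define $r_i$ in the same way from $\theta_i$. These functions are real and supported on $|n|\ll N$.

\begin{proposition}[Major arc estimate]\label{major}\leavevmode
\begin{itemize}
\item[(i)] We have $\|r_1-r_0\|_2^2\ll NW_0^{-1/25}$, uniformly in $W_0$ and $\eps$.
\item[(ii)] For $i=1,2$ let $\Pi_i\in[P_i,Q_i)$ be a power of two, and let $\alpha_i$ be $1$-bounded and supported on primes $p\sim\Pi_i$. Let $\beta$ be $1$-bounded and supported on non-zero integers. Then
\[
\sum_n(\alpha_1*\alpha_2*\beta)(n)\,(r_2-r_1)(n)\ll N\LL^{-c}.
\]
\end{itemize}
\end{proposition}

\begin{proposition}[Minor arc estimate]\label{minor}
Let $\Pi\in[P_1,Q_1)$ be a power of two. There is a set $\mathcal P(\Pi)$, consisting of all but $O(\Pi^{1/2})$ of the primes $p\sim\Pi$, such that
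\[
\sum_{p\in\mathcal P(\Pi)}\sum_n\alpha(p)\beta(n)\,(r-r_2)(pn)\ll N\LL^{-c}
\]
whenever $|\alpha|\le1$ and $\sum_{|n|\ll N/\Pi}|\beta(n)|^4\ll N/\Pi$.
\end{proposition}

The minor arc estimate depends on a third proposition. For $1\le i\le4$ put $L_i=1000^{i-5}L$. Let $I_i$ be the interval $(\exp\exp L_i,\exp\exp2L_i]$, with its endpoints rounded to endpoints of blocks, and let $E_i$ be its right endpoint. Thus $\sum_{\ell\in I_i}1/\ell=L_i+O(1)$.

Call $n$ \emph{poor} in $I_i$ if $\omega(n;I_i)\le\frac45L_i$, and \emph{rich} in $I_i$ if $\omega(n;I_i)\ge\frac32L_i$. Put $H=Q_1^{1200}$. Let $\mathcal A$ be the set of $n\in[X/H,XH]$ which are poor in at least two of the $I_i$. Finally, put
\[
S_g(\alpha)=\sum_{y\in\mathcal Y}e(\alpha g(y)),\qquad S_h(\alpha)=\sum_{z\le Z}e(\alpha h(z)),\qquad K=S_gS_h.
\]

\begin{proposition}[Large value estimate]\label{large}
For $\Pi$ as in Proposition \ref{minor},
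\[
\sum_{n\in\mathcal A}\frac1n\sum_{j\bmod n}\Big|\frac1\Pi\sum_{p\sim\Pi,\ p\nmid n}K(pj/n)\Big|^2\ll N\LL^{-c}.
\]
\end{proposition}

These are proved in Sections \ref{smajor}, \ref{sminor} and \ref{slarge} respectively.

\begin{proof}[Proof of Theorem \ref{general} assuming Propositions \ref{major} and \ref{minor}]
We choose $V$, then $W_0$, then $\eps$. Take $V$ close enough to $1_{(0,2a]}$ in $L^1$ that the smoothing costs at most $\delta N/2$ for large $N$. In case (II), discarding $y\notin\mathcal Y$ costs $O_W(\eps N)$. Remove the absolute values by a phase depending on $(y,z)$, and split this phase into four non-negative parts. It remains to show that $N^{-1}\sum_nf(n)(r-r_0)(n)$ can be made arbitrarily small.

Let $\mathcal P_1$ be the union of the sets $\mathcal P(\Pi)$, and let $\mathcal P_2$ be the set of primes in $(P_2,Q_2]$. Put $S_i=\sum_{p\in\mathcal P_i}1/p$. Then $S_1=\log(1/\eps)+o(1)$ and $S_2\to\infty$. Define
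\[
f^\sharp(n)=\frac1{S_1S_2}\sum_{\substack{n=p_1p_2n'\\p_i\in\mathcal P_i,\ n'\ne0}}\alpha(p_1)\alpha(p_2)f^*(n'),\qquad
\phi(n)=\frac{\omega(n;\mathcal P_1)\,\omega(n;\mathcal P_2)}{S_1S_2}.
\]
Then $|f^\sharp|\le\phi$, and $f^\sharp(n)=f(n)\phi(n)$ unless $p^2\mid n$ for some $p\in\mathcal P_1\cup\mathcal P_2$.

The congruence $x^2+s\equiv0$ has density $p^{-1}+O(p^{-3/2})$ modulo $p$, and density $O(p^{-2})$ modulo $p^2$. Since $Q_2=N^{o(1)}$, Tur\'an's second moment argument and Cauchy--Schwarz give
\[
\sum_n|f-f^\sharp|(n)\,r(n)\ll N(S_1^{-1/2}+o(1)),
\]
uniformly in $\eps$. As $r_0\ll_W1$, the same holds for $r_0$ with a constant depending on $W$.

Now write $r-r_0=(r-r_2)+(r_2-r_1)+(r_1-r_0)$. Split $p_1$ dyadically and apply Proposition \ref{minor} with $|\beta(n)|\le\omega(n;\mathcal P_2)/S_2$. This shows that the first part has correlation $o(N)$ with $f^\sharp$. So does the second, by Proposition \ref{major}(ii) applied to $O(L^4)$ dyadic pieces. Since $\sum_{|n|\ll N}\phi(n)^2\ll N$, the third contributes $O(NW_0^{-1/50})$. Taking $W_0$ large and then $\eps$ small completes the proof.
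\end{proof}

\section{Major arc estimates}\label{smajor}

The function $t\mapsto Xv(Nt)$ is fixed, smooth and compactly supported. Fourier inversion therefore separates $n$ and $s$ in $v(n-s)$ at bounded cost. It also separates all four variables in $v(p_1p_2n'-s)$ when $p_i\sim\Pi_i$ and $|n'|\ll N/\Pi_1\Pi_2$. In all our estimates we may thus replace $r_i(n)$, for $|n|\ll N$, by
\begin{equation}\label{model}
\sum_{\xi\in\Xi_i}B(\xi)e(-n\xi),\qquad B(\xi)=\gamma(\xi)\,\E\eta e(s\xi),
\end{equation}
where $\eta$ is now complex and $1$-bounded. Norms of $B$ are taken in $\ell^2(\Xi_2)$. By \eqref{base} we have $\|B\|\lap1$. By orthogonality,
\begin{equation}\label{onemod}
\sum_{\den\xi=d}|B(\xi)|^2\ll\PP(d\mid s-s').
\end{equation}

\begin{proof}[Proof of Proposition \ref{major}(i)]
By the dual large sieve, it suffices to show that $\sum_{\den\xi\sim U}|B(\xi)|^2\ll U^{-1/25}$ for $U\le N^{1/100}$. For $d\sim U$, the bounds for complete sums give $\PP(d\mid s-s')\ll d^{-1+o(1)}$. Hence the $O(U^{19/20})$ denominators whose squarefull part exceeds $U^{1/10}$ make an acceptable contribution.

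Let $\xi,\xi'$ run over the remaining fractions. The squarefull part of $\den(\xi-\xi')$ is at most $U^{1/5}$, so
\[
|\E e(s(\xi-\xi'))|\ll\frac{U^{1/5+o(1)}}{\den(\xi-\xi')}+U^2N^{-1/6}.
\]
Fix $\xi$ of denominator $d$, and let $d'\sim U$. If an element of $\xi+\frac1{d'}\Z$ has denominator $n$, then $n\mid dd'$ and $n/(n,d')=d/(d,d')$. Modulo $1$ there are at most $(n,d')$ such elements. Thus
\[
\sum_{\xi'}\frac1{\den(\xi-\xi')}\le\sum_{d'\sim U}\tau(dd')\frac{(d,d')}d\ll U^{o(1)}.
\]
By Schur's test, the Gram matrix of the functions $e(s\xi)$ has norm $O(U^{1/5+o(1)})$. This bounds $\sum_\xi|\E\eta e(s\xi)|^2$, and the claim follows as $|\gamma(\xi)|^2\ll1/U$.
\end{proof}

For part (ii) we first remove the imprimitive characters. Identify the fractions of denominator $d$ with $(\Z/d\Z)^\times$. If $p\mid d$, let $\pi_p$ be the orthogonal projection onto the functions which depend only on the numerator modulo $d/p$. If $p\nmid d$, let $\pi_p=0$.

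\begin{lemma}\label{imprim}
We have $\sum_{p>P_1}\|\pi_pB\|^2\ll\LL^{-c}$.
\end{lemma}

\begin{proof}
If $p^2\mid\den\xi$, then $\gamma(\xi+j/p)=\gamma(\xi)$, and so $\pi_pB(\xi)=\gamma(\xi)\E\eta1_{p\mid s}e(s\xi)$. By \eqref{farey} with $\phi(d)=1_{p^2\mid d}$ and \eqref{diag}, these fractions contribute
\[
\ll\sum_{p>P_1}\Big(p^{-2}+\E1_{s\ne s'}1_{p\mid(s,s')}\Delta(s-s')\Big).
\]
A non-zero integer of size $O(N)$ has $O(\LL)$ prime factors. So we may discard atypical $s-s'$, and also the event that $s,s'$ share a prime factor above $R_0$, which has negligible probability. By \eqref{deltam}, what remains is $\lap\sum_{p>P_1}p^{-2}$.

Suppose next that $p$ divides $\den\xi$ exactly once, and write $\xi=\xi'+j/p$ with $p\nmid\den\xi'$. Since $\sum_{j=1}^{p-1}\gamma(j/p)e(sj/p)=\leg{-s}p$, we have
\[
\pi_pB(\xi)=\frac{\gamma(\xi')}{p-1}\,\E\eta\leg{-s}pe(s\xi').
\]
By \eqref{farey} with $U=D/\Pi$, the primes $p\sim\Pi$ contribute
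\[
\ll\Pi^{-1}+\E1_{s\ne s'}\Delta(s-s')|\Sigma|,\qquad\Sigma=\frac1\Pi\sum_{p\sim\Pi}\leg{ss'}p.
\]
It now suffices to show that $\PP(|\Sigma|>\Pi^{-\kappa})$ is negligible for $P_1\le\Pi\le D$.

By Gauss sums, the mean of $\leg sp$ over $(y,z)$ modulo $p$ is $O(p^{-1/2})$. If $\Pi\le R_0$, it follows that $\E\Sigma^{2A}\ll_A\Pi^{-A}$ for every integer $A\geq1$. Indeed, there are $O_A(\Pi^{A+k/2})$ tuples in which exactly $k$ primes occur an odd number of times, and each has expectation $O_A(\Pi^{-k})$. This suffices.

Let $\Pi>R_0$. We may assume that $ss'\ne0$, and we write $ss'=n_0n_1^2$ with $n_0$ squarefree. If $|\Sigma|>\Pi^{-\kappa}$, then Lemma \ref{few} confines $n_0$ to a set of size $N^{14\kappa+o(1)}$. Each value of $n_0$ has probability $O(N^{-1/50})$, by the square sieve. Indeed, the average of $\leg{n_0ss'}p$ over $p\sim N^{1/40}$ is $1-o(1)$ on this event, while its mean square is $O(N^{-1/40+o(1)})$. The lemma follows.
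\end{proof}

\begin{proof}[Proof of Proposition \ref{major}(ii)]
We may assume that $\beta$ is supported on $0<|n|\le N'$, where $N'\asymp N/\Pi_1\Pi_2$. Let $\psi$ run over all characters to moduli $N^{1/100}<d\le D$. For a finitely supported $u$ put
\[
\tilde u(\psi)=\varphi(d)^{-1/2}\sum_{j\bmod d}\overline\psi(j)\sum_nu(n)e(-nj/d).
\]
Our sum is $\sum_\psi\hat B(\psi)\tilde u(\psi)$ with $u=\alpha_1*\alpha_2*\beta$, where $\hat B(\psi)$ are the coefficients of $B$ in an orthonormal basis of characters. The large sieve gives $\sum_\psi|\tilde u(\psi)|^2\ll N^2$.

By Lemma \ref{imprim} we may discard every $\psi$ induced from the modulus $d/p$ for some $p>P_1$. For the remaining $\psi$, replacing $n$ by $pn$ with $p>P_1$ multiplies $\sum_j\overline\psi(j)e(-nj/d)$ by $\psi(p)$, even if $p\mid d$. Therefore
\[
\tilde u(\psi)=\Pi_1\Pi_2A_1(\psi)A_2(\psi)\tilde\beta(\psi),\qquad A_i(\psi)=\frac1{\Pi_i}\sum_p\alpha_i(p)\psi(p).
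\]
Following \cite{MR,MRT}, we divide the characters into three classes.

First consider those with $|A_1|\le\Pi_1^{-\kappa/2}$. Since $D^2\le N/\Pi_1$, the large sieve for $\alpha_2*\beta$ bounds their contribution by $O(N\Pi_1^{-\kappa/2}\|B\|)$.

Next suppose that $|A_1|>\Pi_1^{-\kappa/2}$ and $|A_2|\le\Pi_2^{-\kappa}$. Choose $\nu$ with $\Pi_1^{\nu-1}\le\Pi_2<\Pi_1^\nu$. Then $|A_1A_2|\le\Pi_2^{-\kappa/2}|A_1|^\nu$. If $w$ is a product of $\nu$ primes $p\sim\Pi_1$, then $\sum_{p\sim\Pi_1}(w,p)\le(2\nu+1)\Pi_1$. Counting solutions of $wn=w'n'$, we deduce that
\[
\|\alpha_1^{*\nu}*\beta\|_2^2\ll N'\Pi_1^\nu(2\nu+1)^\nu.
\]
This convolution has length $O(2^\nu\Pi_1^\nu N')$, and $\Pi_1^\nu N'\ge D^2$. Since $\nu\le L^3$, we have $(4\nu+2)^\nu=\Pi_2^{o(1)}$. So the large sieve gives $\sum_\psi|A_1^\nu\tilde\beta|^2\ll N'^2\Pi_2^{o(1)}$. This class therefore contributes $O(N\Pi_2^{-\kappa/3})$.

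Finally suppose that $|A_2|>\Pi_2^{-\kappa}$. The modulus of $\psi$ is its conductor times a $P_1$-smooth number, and there are $N^{o(1)}$ such numbers up to $N$. By Lemma \ref{few}, at most $N^{14\kappa+o(1)}$ moduli occur. By \eqref{onemod} and \eqref{largemod}, each contributes $O(N^{-1/700})$ to $\|B\|^2$. So this class is also acceptable.
\end{proof}

We record one more property of $r_2$. Let $\Pi$ be as in Proposition \ref{minor}, and let $\mathcal B$ be the set of integers with more than $\Pi^{1/2}$ prime factors $p\sim\Pi$.

\begin{lemma}\label{bad}
We have $\|r\|_2^2+\|r_2\|_2^2\lap N$ and $\|r_21_{\mathcal B}\|_2^2\lap N\Pi^{-3}$.
\end{lemma}

\begin{proof}
If $x^2+s=x'^2+s'$ with $x,x'\asymp X$ and $s\ne s'$, then $(x,x')$ is determined by the divisor $x+x'\asymp X$ of $s-s'$. So the bound for $r$ follows from \eqref{diag} and \eqref{deltam}. The bound for $r_2$ follows from \eqref{model} and the dual large sieve.

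Let $u$ run over products of six distinct primes $p\sim\Pi$. Then $1_{\mathcal B}(n)\ll\Pi^{-3}\sum_u1_{u\mid n}$ and $D^2\le N/u$. Given $\zeta$ and $u'\mid u$, at most $u'$ fractions $\xi$ satisfy $u\xi=\zeta$ and $(u,\den\xi)=u'$. By the dual large sieve and Cauchy--Schwarz,
\[
\sum_{|n|\ll N/u}\Big|\sum_{\xi\in\Xi_2}B(\xi)e(-un\xi)\Big|^2\ll\frac Nu\sum_{\xi\in\Xi_2}(u,\den\xi)|B(\xi)|^2.
\]
Since $\sum_u(u,d)/u\ll(1+\omega(d))^6$, the last claim follows from \eqref{base}.
\end{proof}

\section{Minor arc estimates}\label{sminor}

In this section we deduce Proposition \ref{minor} from Proposition \ref{large}. For distinct primes $p,q\sim\Pi$, let $\chi$ be the Kronecker symbol $\leg{4a^2pq}\cdot$. By Siegel's theorem, $L(1,\chi)^{-1}\lap1$. Put
\[
E(t)=\sum_{n\le t}\frac{\mu(n)\chi(n)}n-\frac{1_{t\ge1}}{L(1,\chi)}.
\]

\begin{lemma}\label{tails}
There is a set $\mathcal P(\Pi)$, omitting $O(\Pi^{1/2})$ of the primes $p\sim\Pi$, such that $E(t)\ll\Pi^{-1}(\log t)^{-2}$ for all distinct $p,q\in\mathcal P(\Pi)$ and all $t\ge\Pi^{1000}$.
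\end{lemma}

\begin{proof}
The primitive $L$-functions of conductor at most $Q$ have $O((Q^2T)^{0.03})$ zeros in total with real part at least $0.99$ and height at most $T$ \cite[Theorem 12.2]{Mo}. Take $Q=16\Pi^2$ and $T=\Pi^6$, and delete both primes of each pair for which there is such a zero.

For the other pairs, $1/L(w,\chi)\ll\Pi^{o(1)}$ when $\Re w\ge0.995$ and $|\Im w|\le\Pi^5$. Perron's formula then gives $E(t)\ll\Pi^{-3}$ for $\Pi^{1000}\le t\le\exp\Pi$. For larger $t$, the Siegel--Walfisz theorem gives $E(t)\ll(\log t)^{-3}$.
\end{proof}

From now on $p,q\in\mathcal P(\Pi)$ are distinct and $m=ps'-qs$. Put $I(\beta)=\int v(t)e(\beta t)\,dt$, and define
\begin{align*}
\mathcal R(m)&=\sum_{qx^2-px'^2=m}V(x/X)V(x'/X),&
\mathfrak J(m)&=\int_\R I(q\beta)\overline{I(p\beta)}e(-m\beta)\,d\beta,\\
A_d(m)&=\sum_{\den\zeta=d}\gamma(q\zeta)\overline{\gamma(p\zeta)}e(-m\zeta),&
\Sing_D(m)&=\sum_{d\le D\max((d,p),(d,q))}A_d(m).
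\end{align*}
Note that $\mathfrak J(m)=p^{-1}\int v(t)v((qt-m)/p)\,dt\ll1/\Pi$.

\begin{lemma}\label{circle}
We have
\[
\sum_n(r-r_2)(pn)\,(r-r_2)(qn)\ll N\,\E\eta\eta'1_{m\ne0}|\mathcal R(m)-\mathfrak J(m)\Sing_D(m)|+NQ_1^{-8}.
\]
\end{lemma}

\begin{proof}
Let $\Theta(\alpha)=\sum_t\theta(t)e(t\alpha)$. If $d=\den\xi\le X/Q_1^9$ and $|\beta|\le1/(Q_1dX)$, then Poisson summation and integration by parts give
\begin{equation}\label{poisson}
\Theta(\xi+\beta)=\gamma(\xi)I(\beta)+O_A\big(Xd^{-1/2}(d/X)^A\big).
\end{equation}
For all $\beta$ we also have $I(\beta)\ll_AX(1+N|\beta|)^{-A}$.

Let $\mathfrak M$ be the union of the disjoint arcs $|\alpha-\xi|\le1/(Q_1^5X\den\xi)$ with $\xi\in\Xi_2$. The Fourier transform of $\theta_2$ is $\sum\gamma(\xi)I(\alpha-\xi)$, summed over rationals of denominator at most $D$. Uniformly in $\alpha$, this equals $\Theta1_{\mathfrak M}+O_A(X^{1/2}Q_1^{-A})$. To see this, apply \eqref{poisson} on the arc containing $\alpha$, if there is one. The other fractions with denominator $d\sim U$ are $1/(4U^2)$-separated, so they contribute $O_A(XU^{-1/2}(Q_1^5U/X)^A)$.

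Let $K_\eta(\alpha)=\sum_{y,z}\eta e(\alpha s)$. Then $\int_0^1|K_\eta|^2\ll X$ by \eqref{diag}. By Parseval and Lemma \ref{bad}, our sum equals
\[
\int_{[0,1]\setminus\mathfrak M'}(\Theta K_\eta)(q\alpha)\overline{(\Theta K_\eta)(p\alpha)}\,d\alpha+O(NQ_1^{-8}),
\]
where $\mathfrak M'=\{\alpha:p\alpha\in\mathfrak M\text{ or }q\alpha\in\mathfrak M\}$.

The set $\mathfrak M'$ is a disjoint union of arcs around the fractions $\zeta$ occurring in $\Sing_D$. These have $d=\den\zeta\le X/Q_1^9$, and the radii lie between $1/(Q_1^6dX)$ and $1/(Q_1^5dX)$. The same argument as before gives, uniformly in $\alpha$,
\[
\Theta(q\alpha)\overline{\Theta(p\alpha)}1_{\mathfrak M'}(\alpha)=\sum_\zeta\gamma(q\zeta)\overline{\gamma(p\zeta)}I(q(\alpha-\zeta))\overline{I(p(\alpha-\zeta))}+O_A(XQ_1^{-A}),
\]
where $\zeta$ runs over all rationals with these denominators. So the integral is
\[
\sum_{y,z,y',z'}\eta\eta'\big(\mathcal R(m)-\mathfrak J(m)\Sing_D(m)\big)+O(NQ_1^{-8}).
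\]
Finally $\mathcal R(0)=0$ and $\Sing_D(0)\ll Q_1^2D$, so \eqref{diag} disposes of $m=0$.
\end{proof}

Let $m\ne0$. Write $|m|=m_0m_1$, where $m_1$ is the largest divisor coprime to $2apq$. The function $A_d(m)$ is multiplicative in $d$. If $(d,2apq)=1$, it equals $\chi(d)c_d(m)/d$, where $c_d$ is Ramanujan's sum.

Now let $d_0$ be composed of primes dividing $2apq$. The evaluation of Gauss sums gives $A_{d_0}(m)\ll1$. Moreover $\gamma(j/d_0)$ is unchanged when $j$ is multiplied by the square of a unit congruent to $1$ modulo $2a$. It follows that $A_{d_0}(m)=0$ unless $d_0\mid8apqm_0$. The product of all local densities is
\[
\Sing(m)=\frac{\sigma_0(m)}{L(1,\chi)}\sum_{d\mid m_1}\chi(d),\qquad\sigma_0(m)=\sum_{d_0}A_{d_0}(m)\ll\tau(m_0).
\]

\begin{lemma}\label{hecke}
We have $\E1_{m\ne0}|\mathcal R(m)-\frac12\mathfrak J(m)\Sing(m)|\ll\LL^{-1/5}$.
\end{lemma}

\begin{proof}
If the conic $qx^2-px'^2=m$ has no rational point, then both terms vanish by the Hasse principle. Otherwise identify it with the norm one torus $\mathbf T$ of $\Q(\sqrt{pq})$. Then $\mathcal R(m)$ is the sum over $\mathbf T(\Q)$ of a smooth, compactly supported, factorizable function on the adelic group $\mathbf T(\mathbb A)$.

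The quotient $\mathbf T(\Q)\backslash\mathbf T(\mathbb A)$ is compact, of Tamagawa volume $2$ \cite{We}. Poisson summation therefore expresses $\mathcal R(m)$ as one half of a sum, over the characters $\psi$ of this quotient, of products of local integrals. For $\psi=1$ these integrals are the local densities, and the term is $\frac12\mathfrak J(m)\Sing(m)$.

By Hilbert's Theorem 90, $\psi$ is determined by the Hecke character $\psi'(w)=\psi(w/\bar w)$, which is trivial on rational ideles. Only those $\psi'$ with conductor dividing $4a$ contribute. The number of them with archimedean frequency $|t_\psi|\le T$ is $O(\Pi^{O(1)}T)$ for $T\ge1$.

Parametrize the real conic by $\log(\sqrt qx+\sqrt px')$. Our weight then has bounded derivatives, and support of bounded length. So the real integral is $O_A((1+|t_\psi|)^{-A})$.

At each prime, the integral is at most the local density in modulus. If $\ell\mid m^\flat$, then $\ell$ splits as $\mathfrak l\bar{\mathfrak l}$, and the integral points form two orbits under the local units. The local integral then has modulus $(1-1/\ell)a_\psi(\ell)$, where $a_\psi(\ell)=|1+\psi'(\mathfrak l)|$. Put $a_\psi(\ell)=0$ at inert primes. We obtain
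\[
\mathcal R(m)-\tfrac12\mathfrak J(m)\Sing(m)\ll_A\Pi\,\tau(m/m^\flat)\sum_{\psi\ne1}(1+|t_\psi|)^{-A}\prod_{\ell\mid m^\flat}a_\psi(\ell).
\]

At split primes $a_\psi(\ell)\le\frac32+\Re\psi'(\mathfrak l)$. With $w=1+1/\log R_1$, this gives
\[
\E\prod_{\ell\mid\uu}a_\psi(\ell)\lap\LL^{-1/4}L(w,\chi)^{3/4}|L(w,\psi')|^{1/2}.
\]
For $\psi\ne1$ both $L$-functions are entire, and by convexity they are $O((\Pi(2+|t_\psi|))^{O(1)})$ at $w$. By Lemma \ref{sieve}, the expectation in the statement is $\lap\Pi^{O(1)}\LL^{-1/4}$. This suffices, as $\eps$ is small.
\end{proof}

Let $\Delta_\chi(n)$ be the supremum of $|\sum_{d\mid n,\ \log d\in J}\chi(d)|$ over intervals $J$ of length at most $1$.

\begin{lemma}\label{twisted}
For $1\le i<i'\le4$ we have $\E1_{m\ne0}1_{m^\flat\text{ rich in }I_i\text{ and }I_{i'}}\Delta_\chi(m)\ll\LL^{-c}$.
\end{lemma}

\begin{proof}
By Lemma \ref{sieve} we may replace $m$ by $\uu$, and assume that $\omega(\uu)\le L^{3/2}$. Write $\uu=\uu_1\uu_2$, where $\uu_1$ contains the primes up to $E_i$. For $n\in\Z$, let $M_n$ be the supremum of $|\sum_{d\mid\uu_1,\ \log d\in J}\chi(d)|$ over intervals $J\subset[n,n+2]$. Then $\Delta_\chi(\uu)\le\Delta(\uu_2)\sum_nM_n$. We claim that
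\begin{equation}\label{maximal}
\E\sum_nM_n^2\lap\log E_i.
\end{equation}

Take a randomly translated dyadic grid, with $O(L)$ levels of lengths from $1$ down to about $\LL^{-3}$. Each $J$ is a union of $O(1)$ intervals from each level and parts of two shortest intervals. At the level of length $w$, the sum of the squares of the divisor sums has mean, over the translation, equal to
\[
\sum_{d,d'\mid\uu_1}\chi(dd')\Big(1-\frac{|\log(d/d')|}w\Big)_+=\int_\R\Big|\sum_{d\mid\uu_1}\chi(d)d^{it}\Big|^2k_w(t)\,dt.
\]
Here $k_w\ll\min(w,1/(wt^2))$ is a Fej\'er kernel of mass one. Also
\[
\E\Big|\sum_{d\mid\uu_1}\chi(d)d^{it}\Big|^2\lap\log E_i\cdot|L(1+1/\log E_i+it,\chi)|^2\ll\log E_i\cdot\log^2(\LL+|t|).
\]
So each level contributes $\lap\log E_i$. The partial intervals are bounded by replacing $\chi$ with $1$ at the shortest level. The pole of $\zeta$ is harmless there, because $k_w\ll\LL^{-3}$. Cauchy--Schwarz over the levels now gives \eqref{maximal}.

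At most $O(L^{3/2}\log E_i)$ of the $M_n$ are non-zero. By Chernoff's bound, $\uu$ is rich in $I_j$ with probability $O(\exp(-L_j/10))$. So Cauchy--Schwarz and \eqref{maximal} give
\[
\E1_{\uu_1\text{ rich in }I_i}1_{\omega(\uu_1)\le L^{3/2}}\sum_nM_n\lap\exp(-L_i/20)\log E_i.
\]
Since $L_{i'}\ge1000L_i$, Lemma \ref{delta} gives $\E1_{\uu_2\text{ rich in }I_{i'}}\Delta(\uu_2)\lap1/\log E_i$. As $\uu_1$ and $\uu_2$ are independent, we may multiply these bounds.
\end{proof}

\begin{lemma}\label{trunc}
Summing over distinct $p,q\in\mathcal P(\Pi)$, we have
\[
\sum_{p\ne q}\E\eta\eta'1_{m\ne0}|\tfrac12\Sing(m)-\Sing_D(m)|\ll\Pi^2\LL^{-c}.
\]
\end{lemma}

\begin{proof}
If $\sigma_0(m)\ne0$, the conic is soluble over $\R$ and at all primes dividing $2apq$. Hilbert reciprocity then gives $\chi(m_1)=1$, so $\chi(d)=\chi(m_1/d)$ for $d\mid m_1$. Put $D_0=D\max((d_0,p),(d_0,q))/d_0$. Opening the Ramanujan sums, we find in all cases that
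\begin{multline*}
\tfrac12\Sing(m)-\Sing_D(m)\\
=\sum_{d_0}A_{d_0}(m)\sum_{d\mid m_1}\chi(d)\Big(\frac{1_{d<\sqrt{m_1}}+\frac121_{d=\sqrt{m_1}}-1_{d\le D_0}}{L(1,\chi)}-E(D_0/d)\Big).
\end{multline*}

We may assume that $m$ is typical. Then the number of $d_0$ and the quantity $|\log(\sqrt{m_1}/D_0)|$ are both $\lap1$. So are the supremum and total variation of $E$ on $(0,\Pi^{1000}]$. By Lemma \ref{tails}, the terms $E(D_0/d)$ with $D_0/d>\Pi^{1000}$ contribute $\lap\Delta(m)/\Pi$, which is acceptable. The whole expression is $\lap\Delta(m)$.

By \eqref{deltam}, we may therefore discard any event contained in a disjoint union of cells of probability $O(\LL^{-c})$. This applies to $|m|<N/Q_1$, by \eqref{small} and a subdivision of each range into about $\LL$ intervals. It also disposes of $m_0>Q_1$. In that case $m$ is divisible by one of $O(1)$ specified prime powers in $[Q_1^c,Q_1^2]$.

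For the remaining $m$, partial summation bounds the remaining terms by $\LL^{o(1)}\Delta^*(m)$. Here $\Delta^*(m)\le\Delta_\chi(m)$ is the supremum restricted to ranges of $d$ inside $[XQ_1^{-1100},XQ_1^{1100}]$. If $m^\flat$ is rich in two of the $I_i$, we apply Lemma \ref{twisted}.

Otherwise there are three intervals $I_i$ such that, for every $d\mid m_1$,
\[
\omega(d;I_i)+\omega(m_1/d;I_i)\le\tfrac32L_i+2\omega(m/m^\flat)\le\tfrac85L_i.
\]
Thus $d$ or $m_1/d$ is poor in two of them. For the $d$ occurring in $\Delta^*$, both numbers lie in $[X/H,XH]$. Hence
\[
\Delta^*(m)\le2\,\#\{n\in\mathcal A:n\mid m,\ (n,pq)=1\}.
\]
Now bound $\eta$ by $1_{y\in\mathcal Y}$ and extend the sum to all $p,q\sim\Pi$. Detecting $n\mid m$ by additive characters, we obtain $O(\Pi^2/N)$ times the sum in Proposition \ref{large}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{minor}]
Write $\tilde r=r-r_2$. Lemmas \ref{circle}, \ref{hecke} and \ref{trunc}, with $\mathfrak J\ll1/\Pi$, give
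\begin{equation}\label{gram}
\sum_{p\ne q}\Big|\sum_n\tilde r(pn)\tilde r(qn)\Big|\ll N\Pi\LL^{-c}.
\end{equation}
The set $\mathcal B$ has negligible density among $|n|\ll N/\Pi$. By H\"older's inequality and Lemma \ref{bad}, we may therefore discard $n\in\mathcal B$ from the sum in the proposition. Put $\Gamma_{pq}=\sum_{n\notin\mathcal B}\tilde r(pn)\tilde r(qn)$. By Cauchy--Schwarz, it suffices to show that $\sum_{p,q}|\Gamma_{pq}|\ll N\Pi\LL^{-c}$.

Since $\sum_{p,q}\Gamma_{pq}\ge0$, we need only bound the sum of the positive parts. On the diagonal,
\[
\sum_p\Gamma_{pp}\le(\Pi^{1/2}+1)\|\tilde r\|_2^2\lap N\Pi^{1/2}.
\]
For $p\ne q$ we use $r\ge0$, the inclusion $p\mathcal B\subset\mathcal B$ and Lemma \ref{bad}. These give
\[
\sum_{n\in\mathcal B}\tilde r(pn)\tilde r(qn)\ge-2\|r\|_2\|r_21_{\mathcal B}\|_2-\|r_21_{\mathcal B}\|_2^2\ge-N\Pi^{-3/2}\LL^{o(1)}.
\]
Together with \eqref{gram}, this bounds the positive parts as required.
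\end{proof}

\section{Large value estimates}\label{slarge}

It remains to prove Proposition \ref{large}. We may fix $i<i'$ and assume that every $n\in\mathcal A$ is poor in $I_i$ and $I_{i'}$. The standard bound for the mean of $(4/5)^{\omega(n;I_j)}$ \cite[Theorem 01]{HT} gives
\begin{equation}\label{poor}
\#\{n\le U:n\text{ poor in }I_j\}\ll U\exp(-L_j/50)\qquad(U\ge E_j).
\end{equation}

Define $T\phi(\xi)=\Pi^{-1}\sum_{p\sim\Pi,\ p\nmid\den\xi}\phi(p\xi)$. On the fractions of any one denominator, $T$ is a normal contraction in $\ell^2$. The sum to be estimated is at most
\[
\sum_dw_d\sum_{\den\xi=d}(T|K|)(\xi)^2,\qquad w_d=\sum_{n\in\mathcal A,\ d\mid n}\frac1n.
\]
Divisors of poor numbers are poor. If $d\le X/(HE_i)$, then \eqref{poor} applied to $n/d$ gives $w_d\lap\exp(-L_i/50)/d$. These $d$ are acceptable by \eqref{base}.

For the other $d$ we use $w_d\lap1/d$. They lie in $O(\exp2L_i)$ ranges $d\sim Q$, with $Q=X^{1+o(1)}$ and $Q\le XH$. Fix such a range, and let $\mathcal D$ be the set of $d\sim Q$ which are poor in $I_{i'}$. Then $\#\mathcal D\ll\delta Q$, where now $\delta=\exp(-L_{i'}/50)$. This is a negative power of $\LL$ independent of $\eps$, so we may assume that $H\le\exp(L_1/100)$. Write
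\[
\|\phi\|^2=\frac1Q\sum_{\den\xi\in\mathcal D}|\phi(\xi)|^2.
\]
We must show that the sum of $\|T|K|\|^2$ over the ranges is $O(N\LL^{-c})$.

\subsection{Case (I)}

The large sieve and \eqref{paucity} give $\|S_g^2\|^2\ll H^2NY^2/Q$. For $S_h$ we count solutions of the corresponding congruences, using \eqref{paucity} and the divisor bound. Since $Q=Z^{3+o(1)}$, this gives
\[
\|S_h^2\|^2\ll\#\mathcal D\cdot Z^2+Z^{4+o(1)}\ll\delta QZ^2.
\]
Hence $\|T|K|\|^2\le\|S_g^2\|\|S_h^2\|\ll H\delta^{1/2}N$. As $\delta^{1/2}\le\exp(-10L_i)$, the sum over the ranges is acceptable.

\subsection{Case (II) with $Q>X/Q_0^3$}

There are $O(L)$ such ranges, so it suffices to treat one. Counting solutions of congruences with \eqref{diag} and \eqref{deltam}, we get
\[
\|K\|^2\lap\#\mathcal D\cdot X+N\ll N.
\]
The same argument with $g$ replaced by $h$ gives $\|S_h^2\|^2\lap N$.

Choose an integer $\nu\ge1$ such that $U=\Pi^\nu$ satisfies $\delta^{-1/2}\le UQ/X\le\Pi\delta^{-1/2}$. Then $\nu$ is bounded in terms of $\eps$. Put $\phi=(T^*)^\nu|S_g|^2$. The spectral theorem and Cauchy--Schwarz give
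\[
\|T|K|\|\le\|K\|^{1-1/\nu}\|(T^*)^\nu|K|\|^{1/\nu},\qquad\|(T^*)^\nu|K|\|^2\le\|\phi\|\|S_h^2\|.
\]
So it suffices to prove that $\|\phi\|^2\ll N\LL^{-c}$. We start from the first moment bound
\begin{equation}\label{first}
\sum_{\den\xi\in\mathcal D}\phi(\xi)\le\sum_{\den\xi\in\mathcal D}|S_g(\xi)|^2\ll Q(\#\mathcal D\cdot Y+Y^{2+o(1)})\ll\delta Q^2Y.
\end{equation}

Partition $\R/\Z$ into arcs $J$ of length $\asymp U/N$. Let $\Phi_J$ be the sum of $\phi(\xi)$ over $\xi\in J$ with $\den\xi\in\mathcal D$. We have
\[
\phi(j/d)\ll\frac1U\sum_{\substack{U\le u\le2^\nu U\\(u,d)=1}}|S_g(\bar uj/d)|^2,
\]
where $\bar u$ is the inverse of $u$ modulo $d$. For fixed $u$, the points $\bar uj/d$ with $j/d\in J$ are distinct and lie in $\{\alpha:u\alpha\in J\}$. This set consists of $u$ arcs of length $\asymp1/N$, each containing $O(H^2)$ fractions of denominator at most $2Q$. On each such arc, the supremum of $|S_g|^2$ is $\ll N\int G$, where $G=|S_g|^2+|S_g'/N|^2$. Therefore
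\[
\Phi_J\ll\frac{H^2N}U\int_J\sum_{U\le u\le2^\nu U}\frac1u\sum_{j\bmod u}G\Big(\frac{\alpha+j}u\Big)\,d\alpha.
\]

The integrand is a trigonometric polynomial with constant term $O(UY)$. Let $\Psi$ be its non-constant part. Then
\[
\Phi_J\ll H^2UY+H^2\Big(\frac NU\int_J|\Psi|^2\Big)^{1/2},\qquad\text{so}\qquad\Phi_J^2\ll H^2UY\Phi_J+\frac{H^4N}U\int_J|\Psi|^2.
\]
We claim that $\int_0^1|\Psi|^2\lap Y^2$. Granting this, \eqref{first} and $Y^2\asymp X$ give
\[
\|\phi\|^2\le\frac1Q\sum_J\Phi_J^2\lap H^4N\Big(\delta\frac{UQ}X+\frac X{UQ}\Big)\ll H^5\delta^{1/2}N,
\]
which is sufficient.

By Parseval, $\int_0^1|\Psi|^2$ is bounded by a constant times the number of solutions of
\[
\frac{g_0(y_1^4-y_2^4)}u=\frac{g_0(y_3^4-y_4^4)}{u'}\in\Z\setminus\{0\},\qquad u,u'\asymp U,\quad1\le y_j\le Y.
\]
A non-singular quartic surface has $O(Y^{16/9+o(1)})$ rational points of height at most $Y$ off its lines, uniformly in its coefficients \cite[Theorem 10]{HB}. Since $U=\LL^{O(1)}$, the solutions off the lines number $o(Y^2)$.

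The $48$ lines on a diagonal quartic surface arise from pairing off the four terms. Our solutions on lines thus satisfy $u'y_1^4=uy_3^4$ and $u'y_2^4=uy_4^4$. So we can write
\[
u=wk^4,\quad u'=wk'^4,\quad(y_1,y_2,y_3,y_4)=(kt_1,kt_2,k't_1,k't_2),
\]
with $k\asymp k'$ and $w\mid g_0(t_1^4-t_2^4)$. The density $\varrho(w)$ of this last congruence is multiplicative. It satisfies $\varrho(\ell)\ll1/\ell$, and $\varrho(\ell^j)\ll\min(\ell^{-2},\ell^{-j/6})$ for $j\ge2$. Hence the number of these solutions is
\[
\ll\sum_{k\ll U}k\Big(\frac Yk\Big)^2\sum_{w\ll U}\varrho(w)\ll Y^2(\log U)^{O(1)}\lap Y^2.
\]
This proves the claim.

\subsection{Case (II) with $Q\le X/Q_0^3$}

Here we use the prime factor built into \eqref{Ydef}, a device familiar from Vaughan's iterative method \cite{Va}. Let $A$ be a large constant, chosen before $\eps$, and put $\vartheta=\LL^{-A}$. Exponents written $O(1)$ or $O(A)$ below are uniform in $A$ and $\eps$. By \eqref{paucity} and Lemma \ref{sieve}(i), we have $\|S_h^2\|^2\ll N\LL^{O(1)}$. It therefore suffices to prove that
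\begin{equation}\label{goal}
\|S_g^2\|^2\ll\vartheta^2N\LL^{O(1)}.
\end{equation}

There are $O(L)$ values of $P$ in \eqref{Ydef}, so we may replace $S_g(\alpha)$ by $\sum_{p\sim P}S(p^4\alpha)$. Here $S$ is the sum of $e(\alpha g(y))$ over a set of $y\le Y'=N^{1/4}/P$. Since $Q\le Y'^2$, the same two results give
\begin{equation}\label{fourth}
\sum_{d\le2Q}\frac1d\sum_{j\bmod d}|S(j/d)|^4\ll Y'^4\LL^{O(1)}.
\end{equation}
Each $d$ has $O(\LL)$ prime factors, and the map $d\mapsto d/(d,p^4)$ is $O(1)$-to-one. By H\"older's inequality and \eqref{fourth}, the terms with $p\mid d$ thus contribute $O(PY'^4\LL^{O(1)})$ to \eqref{goal}. This is acceptable.

For the other terms, give $(\Z/d\Z)^\times$ its uniform probability measure, and put
\[
\phi_d(j)=|S(j/d)|,\qquad T_d\phi(j)=\frac1P\sum_{p\sim P,\ p\nmid d}\phi(p^4j).
\]
Their contribution is $O(P^4\sum_{d\sim Q}\|T_d\phi_d\|_4^4)$. The characters modulo $d$ diagonalize $T_d$. Let $n_d$ be the number of them with eigenvalue exceeding $\vartheta$ in modulus. For $\phi\ge0$ we have
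\begin{equation}\label{expand}
\|T_d\phi\|_4^4\ll\vartheta^2\|\phi\|_4^4+n_d^2\|\phi\|_2^4.
\end{equation}

To prove this, let $t\ge4n_d^{1/2}\|\phi\|_2$ and $\phi^t=\phi1_{\phi>t/2}$. Wherever $T_d\phi>t$, we have $T_d\phi^t>t/2$. The $n_d$ exceptional characters contribute at most $t/4$ to $T_d\phi^t$ pointwise. The remainder has $L^2$ norm at most $\vartheta\|\phi^t\|_2$. So $\{T_d\phi>t\}$ has measure at most $16\vartheta^2t^{-2}\|\phi^t\|_2^2$. Integrating against $4t^3\,dt$ gives \eqref{expand}.

The first term of \eqref{expand} is acceptable by \eqref{fourth}. For the second, let $n^*_k$ be the number of primitive characters $\psi$ modulo $k$ with $|\sum_{p\sim P}\psi(p)|\ge\vartheta P/2$. A character modulo $d$ has at most $4^{\omega(d)+1}$ fourth roots, so $n_d\le4^{\omega(d)+1}\sum_{k\mid d}n^*_k$. Since $P\ge P_0$ and $\eps$ is small in terms of $A$, Lemma \ref{few} gives
\[
\sum_{k\le R}n_k^*\ll\LL^{O(A)}R^\kappa\qquad(1\le R\le N).
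\]
Consequently $n_d\le N^\kappa$, and by Minkowski's inequality
\[
\sum_{d\sim Q}n_d^2\ll Q\LL^{15}\Big(\sum_{k\le2Q}n_k^*k^{-1/3}\Big)^2\ll Q\LL^{O(A)}.
\]

Finally $\|\phi_d\|_2^2\ll L(Y'+C_d)$, where $C_d$ counts pairs $y_1\ne y_2$ up to $Y'$ with $d\mid g(y_1)-g(y_2)$. We have $C_d\ll Y'^2N^{-1/700}$ by \eqref{largemod}, and $\sum_dC_d\ll Y'^2N^{o(1)}$ by the divisor bound. Thus
\[
P^4\sum_{d\sim Q}n_d^2\|\phi_d\|_2^4\ll P^2XQ\LL^{O(A)}+N^{1-1/700+2\kappa+o(1)}\ll NQ_0^{-1}\LL^{O(A)}.
\]
For small $\eps$ this is $O(\vartheta^2N)$. This proves \eqref{goal}, and completes the proof of Proposition \ref{large}.

\end{document}
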